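\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}
\newtheorem*{question}{Question}

\begin{document}
\sloppy
\title[Almost normal operators and logarithmic length]
{Hyperinvariant subspaces for almost normal operators and logarithmic length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the invariant subspace problem for Hilbert space operators $T$ whose
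self-commutator $T^*T-TT^*$ is of trace class. We prove that $T$ has a nontrivial
hyperinvariant subspace if $\tr(T^*T-TT^*)\ne0$ or, more generally, if the principal
function of $T$ is not zero. Nothing is assumed about the spectrum of $T$ or the sign
of the self-commutator. Together with the recently settled normal case, this shows that
every trace class perturbation of a hyponormal operator has a nontrivial invariant subspace.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a bounded operator on a separable infinite-dimensional complex Hilbert space
$\Hi$. A closed subspace is {\it nontrivial} if it differs from $\{0\}$ and $\Hi$, and
{\it hyperinvariant} for $T$ if it is invariant under every operator commuting with $T$.
Such subspaces cannot be expected without hypotheses on $T$: an operator with no nontrivial
hyperinvariant subspace is constructed in the preprint \cite{oai}, and an operator with no
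nontrivial invariant subspace has been announced (see \cite{bdk}). On the other hand, the
spectral theorem provides them for nonscalar normal operators. It is an old problem how far
one can move away from normality and still find invariant subspaces.

S.~Brown found invariant subspaces for all subnormal operators \cite{br1}, and later for
{\it hyponormal} operators, $T^*T\ge TT^*$, with thick spectrum \cite{br2}. Thickness
is also required in the extensions due to Prunaru and Eschmeier \cite{pr, ep}.
Even rank one perturbations of normal operators resisted for a long time (see \cite{gg} for the history).
Very recently Guo, Jiang, Wang and Zhu \cite{gjwz} proved that every trace class
perturbation of a subnormal operator has a nontrivial invariant subspace.

\subsection{Almost normal operators} An operator is {\it almost normal} if its self-commutator
$[T^*,T]=T^*T-TT^*$ is of trace class. By the theorem of Berger and Shaw \cite{bs}
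and its extension by Voiculescu \cite{voi}, a trace class perturbation of a hyponormal
operator is almost normal as soon as it has a cyclic vector. So the invariant subspace
problem for almost normal operators contains the problem for all such perturbations.

By the results of Helton and Howe \cite{hh} and of Carey and Pincus \cite{cp}, for an almost
normal $T$ there is a unique real compactly supported function $g_T\in L^1(\Cm)$,
{\it the principal function}, such that
\begin{equation}
\label{trace}
\tr\,[p(T,T^*),q(T,T^*)]=\frac1\pi\int_{\Cm}
\big(\bar\partial p\,\partial q-\partial p\,\bar\partial q\big)\,g_T\,dA
\end{equation}
for all polynomials $p,q$ in $z,\bar z$, whatever the order of the factors $T$ and $T^*$.
Here $dA$ is the area measure. In particular, $\pi\tr[T^*,T]=\int g_T\,dA$ and
$g_{T^*}(z)=-g_T(\bar z)$.

Off the essential spectrum $-g_T(z)$ is the Fredholm index of $T-z$. A nonzero index
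gives an eigenvalue of $T$ or $T^*$, and hence a hyperinvariant subspace. Our main result,
Theorem \ref{main}, says that the conclusion survives on the essential spectrum:
$$
g_T\ne0\quad\Longrightarrow\quad T\text{ has a nontrivial hyperinvariant subspace.}
$$
Note that $g_T$ may be nonzero when the spectrum is as thin as a Jordan arc of positive area
(see \cite{mp}). For earlier results that use the principal function to find invariant
subspaces of some hyponormal operators see \cite{nak, mp}.

\begin{example}
Let $T_\phi$ be the Toeplitz operator on $H^2$ with a bounded symbol such that
$\sum_n |n|\,|\hat\phi(n)|^2<\infty$. It is almost normal and
$\tr[T_\phi^*,T_\phi]=\sum_n n|\hat\phi(n)|^2$. Thus $T_\phi$ has a nontrivial hyperinvariant
subspace whenever the last sum is not zero.
\end{example}

As a consequence, in Theorem \ref{hyp} we extend the theorem of \cite{gjwz} from subnormal
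to arbitrary hyponormal operators. General almost normal operators with $g_T=0$ are not
covered by our method.

\subsection{Logarithmic length} A condition resembling ours appears in the work of Baranov, Belov and Kulikov
\cite{bbk}. They showed that, under regularity assumptions, spectral synthesis for a system
of exponentials fails exactly when the set where its generating function is large has finite
logarithmic length. Finiteness of this length makes a series of corrections, one for each
scale of a lacunary sequence, converge in norm, and this produces a pair of vectors which
witnesses the failure. We use no statement from \cite{bbk}, but our condition for operators has a similar form.

Let $C_\pm$ be the positive and negative parts of $[T^*,T]$, let $B=C_+^{1/2}$ and $T_z=T-z$.
The role of the generating function is played by
\begin{equation}
\label{gen}
G(z,\tau)=\big(I+B(T_zT_z^*+\tau)^{-1}B\big)^{-1},\qquad z\in\Cm,\quad \tau>0.
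\end{equation}
We say that a unit vector $e$ has {\it finite logarithmic length} at $z$ if
\begin{equation}
\label{length}
\int_0^1\langle G(z,\tau)e,e\rangle\,\frac{d\tau}{\tau}<\infty.
\end{equation}
Any operator which has such vectors on a set of positive area has an invariant subspace
(Corollary \ref{crit}). For an almost normal operator we find them on the set $\{g_T>0\}$.

Both facts depend on a differential inequality in $\R^4$ (Lemma \ref{lap}). The computation
behind it resembles those in the construction of instantons in \cite{adhm}.

\subsection{Compact models} By a {\it compact model} of $T$ we mean a nonzero compact operator
$V:\Hi\to L^2(\mu;\Cm^k)$ such that $VTx=zVx$ for all $x$. Here $k<\infty$ and $\mu$ is a
finite positive compactly supported measure in $\Cm$. A measurable $k\times k$ matrix function
$\Phi$ is a {\it symbol} of an operator $S$ if $VSx=\Phi Vx$ for all $x$. Operators intertwined
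with normal ones were studied in \cite{am}, and \cite{pr} applies to them when the support
of $\mu$ is thick. We show that compactness of $V$ can replace thickness.

\subsection*{Organization of the paper} In Section \ref{s2} we obtain a compact model from finite
logarithmic length. In Section \ref{s3} we construct invariant subspaces from a compact model.
Section \ref{s4} contains the proof of the main theorem, and Section \ref{s5} deals with perturbations
of hyponormal operators.
\bigskip

\section{Case of finite logarithmic length}
\label{s2}

In this section $T$ is an arbitrary bounded operator. Since $[T_z^*,T_z]=C_+-C_-$, we may put
$$
L=T_zT_z^*+C_+=T_z^*T_z+C_-.
$$
We will use the following functions of $(z,\tau)$:
$$
R=(L+\tau)^{-1},\qquad R_+=(T_zT_z^*+\tau)^{-1},\qquad R_-=(T_z^*T_z+\tau)^{-1},\qquad M=BR_+B.
$$
Then $D_\pm=R_\pm-R\ge0$, and $G=(I+M)^{-1}$ is a positive invertible contraction which increases with $\tau$.
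From $(L+\tau)R_+B=B(I+M)$ and $D_+=R_+B^2R$ we get
\begin{equation}
\label{alg}
RB=R_+BG,\qquad G=I-BRB,\qquad D_+=RBG^{-1}BR.
\end{equation}
Consequently,
\begin{equation}
\label{energy}
BR(T_zT_z^*+\tau)RB=GMG\le G.
\end{equation}
Also, $\|R\|\le\|R_+\|\le\big((|z|-\|T\|)_+^2+\tau\big)^{-1}$.

\begin{theorem}
\label{model}
Let $E\subset\Cm$ be a bounded set of positive area and let $\Pi(z)$, $z\in E$, be a measurable
family of orthogonal projections of rank $k$, $1\le k<\infty$, such that
\begin{equation}
\label{length2}
\int_0^1\|\Pi(z)G(z,\tau)\Pi(z)\|\,\frac{d\tau}{\tau}<\infty,\qquad z\in E.
\end{equation}
Then for every $x\in\Hi$ the limit
$$
(Vx)(z)=\lim_{\tau\to0}\Pi(z)BR(z,\tau)x
$$
exists a.e.\ on $E$, and $VTx=zVx$, $VBx=\Pi x$. After $E$ is replaced by a suitable subset of
positive area, $V$ is a compact operator from $\Hi$ to $L^2(E,dA;\Hi)$.
\end{theorem}

A measurable choice of an orthonormal basis in $\Ran\Pi(z)$ turns $V$ into a compact model.

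For the proof we write $\tau=|w|^2$, $w\in\Cm$, and regard functions of $(z,\tau)$ as functions on
$\Omega=\{(z,w):w\ne0\}\subset\R^4$. Put
$\Lap=\partial_z\bar\partial_z+\partial_w\bar\partial_w=\frac14\Delta$.

\begin{lemma}
\label{lap}
We have $\Lap R=-RPR$, where
$$
P=\tau D_++T_z^*D_+T_z+\tau D_-+T_zD_-T_z^*\ge0.
$$
\end{lemma}

\begin{proof}
Since $\partial_zR=RT_z^*R$ and $\bar\partial_zR=RT_zR$,
$$
\partial_z\bar\partial_zR=R\,(T_zRT_z^*+T_z^*RT_z-I)\,R.
$$
Substitute $R=R_--D_-$ in the first term in the parentheses and $R=R_+-D_+$ in the second.
As $T_zR_-T_z^*=I-\tau R_+$ and $T_z^*R_+T_z=I-\tau R_-$, the expression in the parentheses
equals $I-2\tau R-P$. It remains to add
$\partial_w\bar\partial_wR=\partial_\tau(\tau\partial_\tau R)=-R^2+2\tau R^3$.
\end{proof}

For a function $u$ on $\Omega$ denote by $u^\circ(z,\tau)$ its mean over the sphere in $\R^4$
with center $(z,0)$ and radius $\sqrt\tau$.

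\begin{lemma}
\label{pot}
Let $u\ge0$ be superharmonic in $\Omega$ and let $\limsup_{p\to\infty}|p|^2u(p)\le q<\infty$.
\begin{enumerate}
\item[(i)] The limit $\beta(z)=\lim_{\tau\to0}u^\circ(z,\tau)/\log\frac1\tau$ exists for a.e.\ $z$,
and $\int\beta\,dA\le\pi q$.
\item[(ii)] If $u$ is a smooth function of $(z,\tau)$, then
$\int_\Cm\int_0^\infty(-\Lap u)\,d\tau\,dA\le\pi q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The plane $\{w=0\}$ is polar in $\R^4$, so $u$ extends to a nonnegative superharmonic function
on $\R^4$ which tends to zero at infinity. By the Riesz decomposition theorem,
$u(p)=\int|p-p'|^{-2}d\sigma(p')$, where $\sigma=-\pi^{-2}\Lap u\ge0$ (see \cite[Chapters 4, 5]{ag}).
The mean of $|\cdot-p'|^{-2}$ over a sphere with center $p$ and radius $r$ is
$\min(r^{-2},|p-p'|^{-2})$. Letting $r\to\infty$ we get $\sigma(\R^4)\le q$. This gives (ii),
since the volume element is $\pi\,d\tau\,dA$.

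Let $\sigma(z,s)$ be the $\sigma$-measure of the ball with center $(z,0)$ and radius $s$. Then
\begin{equation}
\label{mean}
u^\circ(z,\tau)=2\int_{\sqrt\tau}^\infty\sigma(z,s)\,\frac{ds}{s^3}.
\end{equation}
Apply the Lebesgue--Besicovitch differentiation theorem to $\sigma$ and the area measure on the
plane $\{w=0\}$. It shows that $\sigma(z,s)/s^2$ has a finite limit $\beta(z)$ as $s\to0$ for a.e.\ $z$,
and that $\int\beta\,dA\le\pi\sigma(\R^4)$. Now (i) follows from \eqref{mean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
By Lemma \ref{lap}, the function $u=\langle Rx,x\rangle$ satisfies the hypotheses of Lemma \ref{pot}
with $q=\|x\|^2$. By \eqref{alg},
$$
-\Lap u\ge\tau\langle D_+Rx,Rx\rangle=\tau\|G^{-1/2}BR^2x\|^2 .
$$
Hence
\begin{equation}
\label{square}
\int_\Cm N_x\,dA\le\pi\|x\|^2,\qquad\text{where}\quad
N_x(z)=\int_0^\infty\tau\|G^{-1/2}BR^2x\|^2\,d\tau.
\end{equation}
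Put $V_\tau x=\Pi BR(\cdot,\tau)x$, and let $\ell(z,\tau)$ be the integral in \eqref{length2} taken over
$(0,\tau)$. We have $\partial_\tau V_\tau x=-\Pi G^{1/2}\cdot G^{-1/2}BR^2x$, so the Cauchy--Schwarz
inequality gives
$$
\|V_\tau x(z)-V_{\tau'}x(z)\|^2\le\ell(z,\tau)N_x(z),\qquad 0<\tau'<\tau\le1.
$$
Thus the limit exists a.e. By Egorov's theorem we may shrink $E$ so that $\ell(z,\tau)\to0$
uniformly on $E$. Then $V_\tau\to V$ in the operator norm by \eqref{square}. Each $V_\tau$ is a
Hilbert--Schmidt operator, because $\Pi BR$ has rank at most $k$ and norm at most $\|B\|/\tau$.
So $V$ is compact.

By \eqref{length2} and the monotonicity of $G$, $\|\Pi G\Pi\|\to0$ as $\tau\to0$. By \eqref{energy},
$\|\Pi BRT_z\|^2\le\|\Pi G\Pi\|$, whence $VTx=zVx$. Finally, $V_\tau Bx=\Pi x-\Pi Gx\to\Pi x$.
\end{proof}
\bigskip

\section{Invariant subspaces from a compact model}
\label{s3}

The proof of the next theorem follows the scheme of successive corrections of S.~Brown \cite{br1}.
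We have no bounded functional calculus to supply the corrections, and we obtain them by
random sampling, in the spirit of Maurey's empirical method.

\begin{theorem}
\label{inv}
Let $T$ be a nonscalar operator and let $S_1,S_2,\dots$ commute with $T$. Assume that $T$ has a compact
model in which every $S_j$ has a symbol $\Phi_j$. Then $T,S_1,S_2,\dots$ have a common nontrivial
invariant subspace.
\end{theorem}

\begin{proof}
If $T^*$ has an eigenvalue $\bar\lambda$, we take the closure of $\Ran(T-\lambda)$. So assume that it
has none. Let $\A$ be the unital algebra generated (algebraically) by $T$ and the $S_j$. Each of its elements has a symbol,
which is a polynomial in $z$ and the $\Phi_j$. We will find nonzero $x,y\in\Hi$ such that
$\langle Sx,y\rangle=0$ for all $S\in\A$. The closure of $\A x$ is then the required subspace.
\medskip
\\
{\bf Step 1. Choice of the model.}
Among all models satisfying the hypothesis choose one with the least $k$. Discard the largest set on
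which all the functions $Vx$ vanish. After that, the restriction of $V$ to any set of positive
measure is again such a model.

For a.e.\ $z$ the matrices $\Phi_j(z)$ have no common nontrivial invariant subspace. Indeed, otherwise
we can select such a subspace measurably, with constant dimension, on a set of positive measure.
A measurable unitary change of basis on this set makes all $\Phi_j$ block upper triangular.
Write $V=(V',V'')$ accordingly. If $V''\ne0$, then $V''$ is a model with a smaller $k$ in which all
$S_j$ have symbols. If $V''=0$, then $V'$ is such a model.

By Burnside's theorem, for a.e.\ $z$ some $k^2$ products of the matrices $\Phi_j(z)$ (the empty
product is allowed) form a basis of the matrix algebra $M_k$. There are countably many choices,
so one of them works on a set of positive measure. Restrict $\mu$ to a smaller set of positive measure on
which these $k^2$ products are sufficiently close to a fixed basis. Taking linear combinations, we obtain a linear
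map $Y\mapsto S_Y$ from $M_k$ to $\A$ such that $S_Y$ has a symbol $\Phi_Y$ with
\begin{equation}
\label{units}
\|\Phi_Y(z)-Y\|\le0.01\|Y\|\qquad\mu\text{-a.e.}
\end{equation}
Restricting $\mu$ once more, we make each $\Phi_j$ bounded. From now on the model is fixed.
Put $W=V^*$, so that $T^*W\phi=W(\bar z\phi)$.
\medskip
\\
{\bf Step 2. Construction of cells.}
We claim that there is a constant $K$ with the following property. For every $\eps>0$, every
set $E_0$ of positive measure contains a set $Q$ of positive measure such that, for some $\Lambda>0$,
\begin{enumerate}
\item[(a)] $\|W\phi\|\le K\Lambda\mu(Q)\|\phi\|_\infty$ for all bounded $\phi$ vanishing off $Q$;
\item[(b)] for each $a\in\Cm^k$ there is $v\in\Hi$ with
$$
|Vv-a|\le|a|/4\ \text{ on }Q,\qquad\|v\|\le K|a|/\Lambda,\qquad\|Vv\|_2\le\eps|a|/\Lambda.
$$
\end{enumerate}
We call such $Q$ an {\it $\eps$-cell}. Note that (b) implies
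\begin{equation}
\label{small}
\Lambda^2\mu(Q)\le2\eps^2.
\end{equation}

There is $\delta>0$ such that $\|Vu\|_2\le\eps/16$ whenever $\|u\|=1$ and
$\|(T^*-\bar\lambda)u\|\le2\delta$ for some $\lambda$. Otherwise, since $V$ is compact, a weak limit of
such vectors with $\delta\to0$ would be an eigenvector of $T^*$. We may assume that $E_0$ lies in a disc
$\{|z-\lambda|\le\delta\}$. Put
$$
\kappa=\sup\big\{\|W\phi\|\,\mu(E)^{-1/2}:\ E\subset E_0,\ \mu(E)>0,\ |\phi|\le\chi_E\big\}.
$$
Then $0<\kappa\le\|V\|$. Choose $E$ and $\phi$ for which this ratio is at least $\kappa/2$, and put
$$
\Lambda=\kappa\mu(E)^{-1/2},\qquad u=W\phi/\|W\phi\|.
$$
Since $|(\bar z-\bar\lambda)\phi|\le\delta\chi_E$, we have $\|(T^*-\bar\lambda)u\|\le2\delta$, and so
$\|Vu\|_2\le\eps/16$. By duality,
$$
\int_E|Vu|\,d\mu\ge\frac{\Lambda\mu(E)}2,\qquad
\int_{E'}|Vu|\,d\mu\le\kappa\mu(E')^{1/2},\quad E'\subset E.
$$
For $E'=\{z\in E:|Vu|>8\Lambda\}$ the second inequality gives first $\mu(E')\le\mu(E)/64$ and then
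$\int_{E'}|Vu|\,d\mu\le\Lambda\mu(E)/8$. The part of $E$ where $|Vu|<\Lambda/8$ also contributes at most
$\Lambda\mu(E)/8$. Hence $\Lambda/8\le|Vu|\le8\Lambda$ on a subset of $E$ of measure at least $\mu(E)/32$.

The shell $\{1/8\le|\xi|\le8\}\subset\Cm^k$ is compact. So there are a point $\xi$ in it and a set
$Q\subset E$ such that
$$
|Vu-\Lambda\xi|\le0.1\Lambda|\xi|\ \text{ on }Q,\qquad\mu(Q)\ge c\mu(E),
$$
where $c>0$ depends only on $k$. Since $\kappa\mu(Q)^{1/2}\le c^{-1/2}\Lambda\mu(Q)$, we get (a).
Given $a$, take a matrix $Y$ with $Y(\Lambda\xi)=a$ and $\|Y\|=|a|/(\Lambda|\xi|)\le8|a|/\Lambda$, and put
$v=S_Yu$. Then $Vv=\Phi_YVu$, and (b) follows from \eqref{units} and the boundedness of the map $Y\mapsto S_Y$.
\medskip
\\
{\bf Step 3. A correction.}
Let $x\in\Hi$ and $h\in L^\infty(\mu;\Cm^k)$ satisfy $\int|Vx|\,|h|\,d\mu<\eta$. We will find $x'\in\Hi$
and $h'\in L^\infty(\mu;\Cm^k)$ such that
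\begin{equation}
\label{step}
\int|Vx'|\,|h'|\,d\mu<\frac\eta2,\qquad\|x'-x\|^2+\|Wh'-Wh\|^2\le24K^2\eta.
\end{equation}

Put $f=Vx$. Fix $n$ so large that the integral of $|f|\,|h|$ over the complement of the set
$\{1/n\le|f|\le n,\ |h|\ge1/n\}$ is less than $0.01\eta$. Split this set into finitely many parts on each of which
$$
|f-a|\le0.01|a|,\qquad b\le|h|\le2b
$$
for some $a\in\Cm^k$, $|a|\ge1/n$, and some $b>0$. Next fix $\eps>0$ such that
$$
3n\|h\|_\infty\eps^2\le0.01,\qquad\eps\|h\|_2\le\sqrt\eta/30.
$$
By Step 2, a maximal disjoint family of $\eps$-cells in any of the parts covers it up to a null set.
Hence there are finitely many disjoint $\eps$-cells $Q_i$, each lying in one of the parts, such that
the integral of $|f|\,|h|$ off $\bigcup Q_i$ is less than $0.02\eta$. Let $\Lambda_i,a_i,b_i$ be the
corresponding constants, and let $v_i$ be the vector given by (b) for $a_i$. Put
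$$
s_i=\int_{Q_i}|f|\,|h|\,d\mu,\qquad p_i=\frac{s_i\Lambda_i^2}{|a_i|^2}.
$$
Then $\sum s_i<\eta$, and $0<p_i\le0.01$ by \eqref{small} and the choice of $\eps$. Let $\omega_i$ be
independent random variables equal to $1$ with probability $p_i$ and to $0$ otherwise. Define
$$
x'=x-\sum_i(\omega_i-p_i)v_i,\qquad h'=h+\sum_i\Big(\frac{\omega_i}{p_i}-1\Big)h\chi_{Q_i}.
$$
Thus we concentrate $h$ on the selected cells and nearly cancel $f$ there.

The summands are independent and have mean zero. Since $s_i\ge0.99|a_i|b_i\mu(Q_i)$, (a) and (b) give
$$
\E\|x'-x\|^2\le\sum_ip_i\|v_i\|^2\le K^2\eta,\qquad
\E\|Wh'-Wh\|^2\le\sum_i\frac{\big(2K\Lambda_ib_i\mu(Q_i)\big)^2}{p_i}\le5K^2\eta.
$$
Put $\rho=\big(\sum_jp_j|Vv_j|^2\big)^{1/2}$. By (b), $\|\rho\|_2\le\eps\sqrt\eta$. On $Q_i$ we have
$h'=\omega_ih/p_i$, and if $\omega_i=1$, then
$$
Vx'=\big(f-(1-p_i)Vv_i\big)-\sum_{j\ne i}(\omega_j-p_j)Vv_j.
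$$
On $Q_i$ the first term has modulus at most $(0.01+0.25+0.0125)|a_i|\le0.28|f|$. The second term is
independent of $\omega_i$, and the mean of its modulus is at most $\rho$. Therefore
$\E(|Vx'|\,|h'|)\le(0.28|f|+\rho)|h|$ on $Q_i$. Off the cells $h'=h$ and $\E|Vx'|\le|f|+\rho$. Altogether,
$$
\E\int|Vx'|\,|h'|\,d\mu\le0.28\eta+0.02\eta+\eps\sqrt\eta\,\|h\|_2\le\frac\eta3.
$$
By Markov's inequality, the two conditions in \eqref{step} fail with probabilities at most $2/3$ and $1/4$.
So some outcome satisfies both.
\medskip
\\
{\bf Step 4. Construction of $x$ and $y$.}
Let $\eta=(20K)^{-2}$. Choose a bounded $h_0$ with $\|Wh_0\|=1$. Since $V$ is compact and $\dim\Hi=\infty$,
there is a unit vector $x_0$ with $\int|Vx_0|\,|h_0|\,d\mu<\eta$. Iterating Step 3, we get $x_n$ and $h_n$ with
$\int|Vx_n|\,|h_n|\,d\mu<2^{-n}\eta$. As $\sum_{n\ge0}(24K^22^{-n}\eta)^{1/2}<1$, the sequences $x_n$ and $Wh_n$
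converge to nonzero vectors $x$ and $y$. Every $S\in\A$ has a bounded symbol $\Phi$, and so
$$
|\langle Sx,y\rangle|=\lim_n|\langle\Phi Vx_n,h_n\rangle|\le\|\Phi\|_\infty\lim_n2^{-n}\eta=0.
\qedhere
$$
\end{proof}

For a scalar operator $G\equiv I$, so \eqref{length} fails. Hence Theorems \ref{model} and \ref{inv} give the following criterion.

\begin{corollary}
\label{crit}
Let $T$ be a bounded operator. Assume that on a set of positive area there is a measurable family of unit vectors
$e(z)$ satisfying \eqref{length}. Then $T$ has a nontrivial invariant subspace.
\end{corollary}
\bigskip

\section{Case of nonzero principal function}
\label{s4}

\begin{theorem}
\label{main}
Let $T$ be an almost normal operator whose principal function does not vanish almost everywhere.
Then $T$ has a nontrivial hyperinvariant subspace. In particular, this is so if $\tr[T^*,T]\ne0$.
\end{theorem}

We keep the notation of Section \ref{s2}. The operators $C_+$ and $M(z,\tau)$ are now of trace class.
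Let $c_1\ge c_2\ge\dots$ and $m_1(z,\tau)\ge m_2(z,\tau)\ge\dots$ be their eigenvalues, completed by zeros if necessary, and put
$$
u_k=\sum_{j>k}\log(1+m_j),\qquad k\ge0.
$$
The principal function will force $G(z,\tau)$ to be small in some direction at each small scale.
To obtain \eqref{length} we must show that this direction stabilizes. The next two lemmas provide the spectral gap
needed for that.

\begin{lemma}
\label{super}
Each $u_k$ satisfies the hypotheses of Lemma \ref{pot} with $q=\sum_{j>k}c_j$.
\end{lemma}

\begin{proof}
The bound at infinity follows from $m_j\le c_j\|R_+\|$. The function $u_k$ is continuous in $\Omega$,
since $M$ is continuous in the trace norm. It remains to check the mean value inequality. Put
$$
X_1=\bar\partial_zG=-BRT_zRB,\qquad X_2=\bar\partial_wG=wBR^2B.
$$
By Lemma \ref{lap} and \eqref{alg},
$$
\Lap G=BRPRB\ge BR(T_z^*D_+T_z+\tau D_+)RB=X_1^*G^{-1}X_1+X_2^*G^{-1}X_2.
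$$
For a closed subspace $F$ with the embedding $J:F\to\Hi$ put $G_F=J^*GJ$ and $u_F=-\log\det G_F\ge0$.
We have $G^{-1}\ge JG_F^{-1}J^*$, because $G^{1/2}JG_F^{-1}J^*G^{1/2}$ is an orthogonal projection.
So, if $\dim F<\infty$ and $Y_i=J^*X_iJ$, then
$$
\Lap\log\det G_F=\tr\Big(G_F^{-1}\big(\Lap G_F-Y_1^*G_F^{-1}Y_1-Y_2^*G_F^{-1}Y_2\big)\Big)\ge0.
$$
Thus $u_F$ is superharmonic. Exhausting an arbitrary $F$ by finite-dimensional subspaces and using
Fatou's lemma, we get the mean value inequality for every $u_F$.

The eigenvalues of $I-G$ are $m_j/(1+m_j)$. By the minimax principle, $u_k$ is the pointwise minimum of $u_F$ over
all $F$ of codimension $k$. Hence $u_k$ satisfies the mean value inequality too.
\end{proof}

We will also need a comparison of values at nearby points. If $|z'-z|^2\le\tau$, then
$T_{z'}T_{z'}^*+\tau\le3(T_zT_z^*+\tau)$, and the same holds with $z$ and $z'$ interchanged. Therefore
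\begin{equation}
\label{harn}
\tfrac13R_+(z,\tau)\le R_+(z',\tau')\le\frac{3\tau}{\tau'}R_+(z,\tau),\qquad|z'-z|^2\le\tau,\quad0<\tau'\le\tau.
\end{equation}
The same argument applies to $R$. So $u=\langle Rx,x\rangle$ satisfies $u\le3u^\circ$, and Lemma \ref{pot}(i)
shows that for each $x\in\Hi$ and a.e.\ $z$
\begin{equation}
\label{log}
\|BRx\|^2+\|(T_zT_z^*+\tau)^{1/2}Rx\|^2=\langle Rx,x\rangle=O\big(\log\tfrac1\tau\big),\qquad\tau\to0.
\end{equation}

\begin{lemma}
\label{expo}
For a.e.\ $z$ the limits
$$
\alpha_j(z)=\lim_{\tau\to0}\frac{\log(1+m_j(z,\tau))}{\log(1/\tau)},\qquad j\ge1,
$$
exist, and $g_T(z)\le\sum_j\alpha_j(z)<\infty$.
\end{lemma}

\begin{proof}
Let $\beta_k$ be the function given by Lemma \ref{pot}(i) for $u_k$. The sequence $\beta_k$ decreases and
$\int\beta_k\,dA\to0$, so $\beta_k\to0$ a.e. The mean of $\log(3\tau/|w|^2)$ over the sphere with center $(z,0)$
and radius $\sqrt\tau$ is an absolute constant. Hence, by \eqref{harn},
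$$
\log(1+m_j(z,\tau))=u_{j-1}^\circ(z,\tau)-u_j^\circ(z,\tau)+O(1).
$$
Thus $\alpha_j=\beta_{j-1}-\beta_j$ exists and $\sum_j\alpha_j=\beta_0<\infty$ a.e.

We have $u_0=\log\det\big((L+\tau)R_+\big)$, while $\det\big((L+\tau)R_-\big)=\det(I+C_-R_-)\ge1$. Therefore
$$
u_0\ge d:=\log\det\big((T_z^*T_z+\tau)(T_zT_z^*+\tau)^{-1}\big).
$$
Note that $(T_z^*T_z)^n-(T_zT_z^*)^n=[T_z^*,T_z(T_z^*T_z)^{n-1}]$. For fixed $z$ and large $\tau$, \eqref{trace} gives
$$
d=\sum_{n\ge1}\frac{(-1)^{n-1}}{n\tau^n}\tr\big((T_z^*T_z)^n-(T_zT_z^*)^n\big)
=\frac1\pi\int_\Cm\frac{g_T(\zeta)\,dA(\zeta)}{|\zeta-z|^2+\tau}.
$$
Both $d$ and the last integral are real analytic in $\tau>0$, so they agree for all $\tau$. Thus $d$ is the potential of
the signed measure $\pi^{-1}g_T\,dA$ on the plane $\{w=0\}$. By \eqref{mean},
$d^\circ(z,\tau)/\log\frac1\tau\to g_T(z)$ at the Lebesgue points of $g_T$. Hence $\beta_0\ge g_T$ a.e.
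\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly, $T$ is not scalar. Passing to $T^*$ if necessary, we may assume that $g_T>0$ on a set of positive area.
Put $\tau_n=2^{-n}$, $G_n=G(z,\tau_n)$ and $R_n=R(z,\tau_n)$.
\medskip
\\
{\bf Step 1. Vectors of finite logarithmic length.}
Here we argue as in Raghunathan's proof of the multiplicative ergodic theorem \cite{rag}. By Lemma \ref{expo},
for a.e.\ $z$ with $g_T(z)>0$ the sequence $\alpha_j(z)$ is nonzero and decreases to zero. So there are
an index $k$, rational numbers $0<a<b$, an integer $n_0\ge1$ and a bounded set $E$ of positive area such that
$$
1+m_k(z,\tau_n)\ge\tau_n^{-b},\qquad1+m_{k+1}(z,\tau_n)\le\tau_n^{-a},\qquad z\in E,\quad n\ge n_0.
$$
For these $z$ and $n$, let $\Pi_n=\Pi_n(z)$ be the spectral projection of $G_n$ for the interval $[0,\tau_n^b]$.
It is measurable in $z$, has rank $k$, and
\begin{equation}
\label{gap}
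\|\Pi_nG_n\Pi_n\|\le\tau_n^b,\qquad G_n\ge\tau_n^a(I-\Pi_n).
\end{equation}
Put $\theta=(b-a)/2$. For a unit vector $v\in\Ran\Pi_n$,
$$
\tau_{n+1}^a\|(I-\Pi_{n+1})v\|^2\le\langle G_{n+1}v,v\rangle\le\langle G_nv,v\rangle\le\tau_n^b.
$$
Since the ranks are equal and finite, $\|\Pi_{n+1}-\Pi_n\|=\|(I-\Pi_{n+1})\Pi_n\|=O(\tau_n^\theta)$. Hence $\Pi_n$
converges to a projection $\Pi$ of rank $k$, and
$$
\|\Pi-\Pi_n\|=O(\tau_n^\theta),\qquad\|\Pi G_n\Pi\|\le\tau_n^b+\|(I-\Pi_n)\Pi\|^2=O(\tau_n^{2\theta}).
$$
As $G$ increases with $\tau$, condition \eqref{length2} holds. Let $V$ be the compact operator from Theorem \ref{model}.
Shrinking $E$, we find $y_1,\dots,y_k\in\Hi$ such that the vectors $\Pi(z)y_j$ form a basis of $\Ran\Pi(z)$ for
all $z\in E$. Orthonormalizing this basis, we identify $\Ran\Pi(z)$ with $\Cm^k$ and regard $V$ as a compact model.
\medskip
\\
{\bf Step 2. Every operator commuting with $T$ has a symbol.}
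Let $ST=TS$, $\|S\|\le1$. Put $U_n=\Pi_nBR_n$. By \eqref{log} and Step 1, $U_nx\to(Vx)(z)$ for each $x$ and
a.e.\ $z\in E$. Write $A_n=T_zT_z^*+\tau_n$. Since $S$ commutes with $T_z$, we have $SA_nS^*\le A_n$. So
\eqref{energy} and \eqref{gap} yield
$$
\|U_nSA_n^{1/2}\|\le\tau_n^{b/2}.
$$
Next, $\|A_n^{-1/2}BG_n^{1/2}\|^2=\|I-G_n\|\le1$ and $\|G_n^{-1/2}(I-\Pi_n)\|\le\tau_n^{-a/2}$. Therefore
$$
\|U_nSB(I-\Pi_n)\|\le\tau_n^\theta.
$$
Apply $U_nS$ to the identity $x=A_nR_nx+B(I-\Pi_n)BR_nx+BU_nx$. By the last two estimates and \eqref{log},
for each $x$ and a.e.\ $z\in E$,
\begin{equation}
\label{comm}
\|U_nSx-(U_nSB)U_nx\|\le2\tau_n^\theta\langle R_nx,x\rangle^{1/2}\to0.
\end{equation}

Put $x_j=By_j$, so that $Vx_j=\Pi y_j$. Fix $x\in\Hi$. For a.e.\ $z\in E$ and all large $n$ the vectors $U_nx_j$ form
a basis of $\Ran\Pi_n$. So $U_nx=\sum_jt_{j,n}U_nx_j$, where $t_{j,n}\to t_j$ and $Vx=\sum_jt_jVx_j$ at the point $z$.
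Applying \eqref{comm} to $x,x_1,\dots,x_k$, we get $U_nSx-\sum_jt_{j,n}U_nSx_j\to0$, that is,
$$
(VSx)(z)=\sum_jt_j\,(VSx_j)(z).
$$
Thus the matrix $\Phi(z)$ which sends $(Vx_j)(z)$ to $(VSx_j)(z)$, $1\le j\le k$, is a symbol of $S$.
\medskip
\\
{\bf Step 3. End of the proof.}
Choose a sequence $S_j$ which is dense in the unit ball of the commutant of $T$ in the weak operator topology.
By Theorem \ref{inv} the $S_j$ have a common nontrivial invariant subspace. It is invariant under their weak limits,
and so it is hyperinvariant for $T$.
\end{proof}
\bigskip

\section{Trace class perturbations of hyponormal operators}
\label{s5}

\begin{theorem}
\label{hyp}
Let $S$ be a hyponormal operator and let $K$ be of trace class. Then $T=S+K$ has a nontrivial invariant subspace.
If $0<\tr[S^*,S]<\infty$, then $T$ has a nontrivial hyperinvariant subspace.
\end{theorem}

\begin{proof}
The difference $[T^*,T]-[S^*,S]=[S^*,K]+[K^*,T]$ is of trace class and has zero trace. So the second statement
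follows from Theorem \ref{main}.

If $\tr[S^*,S]=0$, then $S$ is normal, and we use the theorem of \cite{gjwz} stated in the Introduction.
This is the only place where it is needed.

Finally, let $\tr[S^*,S]=\infty$. We show that $T$ has no cyclic vector, following \cite{voi}. Assume that $x$ is cyclic, and
let $P_n$ be the orthogonal projection onto the span of $x,Tx,\dots,T^nx$. Then $P_n\uparrow I$, and $(I-P_n)TP_n$
has rank at most one. Hence, in terms of Hilbert--Schmidt norms,
$$
\tr P_n[T^*,T]P_n=\|(I-P_n)TP_n\|_{HS}^2-\|P_nT(I-P_n)\|_{HS}^2\le\|T\|^2.
$$
But the left-hand side tends to infinity, a contradiction.
\end{proof}

\begin{remark}
{\rm By \cite{bs}, the second statement of Theorem \ref{hyp} applies to every nonnormal hyponormal operator $S$ with
a finite cyclic set. The proof also gives an invariant subspace for any $T$ such that $\tr C_-<\infty$ and
$\tr C_+\ne\tr C_-$, the value $\tr C_+=\infty$ being allowed.}
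\end{remark}

If $g_T=0$, then Lemma \ref{expo} gives no positive exponent, and Theorem \ref{main} does not extend to this case by our argument.

\begin{question}
Does every almost normal operator with zero principal function have a nontrivial invariant subspace?
\end{question}

\end{document}
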